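\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,width=160mm,top=25mm,bottom=30mm]{geometry}
\usepackage{amsmath,amssymb,enumitem}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\Eb}{\overline E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\bS}{\mathbf S}
\newcommand{\EE}{\mathbb E}

\title{Guessing cutsets and first-order phase transitions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the random-cluster and Potts models on amenable transitive graphs of superlinear growth.
\begin{itemize}[leftmargin=*]
\item We show that there is an absolute constant $q_0$ such that, on all of these graphs, the phase transition is discontinuous for every $q\ge q_0$. In particular, the threshold for a first-order transition on $\mathbb Z^d$ is bounded uniformly in $d\ge2$.
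\item We show that for every $q\ge2$, an infinite cluster at inverse temperature $\beta$ on such a graph of degree $D$ has density $1-O(1/(\beta D))$.
\end{itemize}
The proofs build on the method of Easo, Severo and Tassion for counting cutsets with a randomized algorithm.
\end{abstract}

\maketitle

\section{Main results}

Throughout, $G=(V,E)$ is an infinite, connected, simple, vertex-transitive graph of finite degree $D$, with a fixed vertex $o$. Write $B_r(x)$ for the ball of radius $r$ around $x$, $|B_r|$ for its size, and $\partial S$ for the set of edges with exactly one endpoint in $S$. The graph has \emph{superlinear growth} if $|B_r|/r$ is unbounded. It is \emph{amenable} if it has a \emph{F{\o}lner sequence}, that is, a sequence of finite sets $\Lambda$ along which $|\partial\Lambda|/|\Lambda|\to0$.

For $q\ge1$ and $\beta>0$, let $\phi^0$ and $\phi^1$ be the free and wired random-cluster measures on $G$ with cluster weight $q$ and edge parameter $p=1-e^{-\beta}$. Set
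\[
\theta^i(\beta):=\phi^i(o\leftrightarrow\infty),\qquad
\beta_c:=\inf\{\beta:\theta^1(\beta)>0\}.
\]
By \cite{DGRSY,EST}, we have $\beta_c<\infty$ exactly when $G$ has superlinear growth.

On a given lattice $\mathbb Z^d$ with $d\ge2$, the transition is known to be discontinuous when $q$ is large enough in terms of $d$ \cite{KS,LMMRS}. Our first theorem removes both the lattice structure and the dependence on the graph.

\begin{theorem}\label{thm:main}
There is an absolute constant $q_0<\infty$ such that for every amenable transitive graph of superlinear growth and every real $q\ge q_0$,
\[
\theta^0(\beta_c)=0\qquad\text{and}\qquad\theta^1(\beta_c)\ge\tfrac12 .
\]
\end{theorem}

The jump comes from a range of forbidden densities that does not depend on $q$.

\begin{theorem}\label{thm:gap}
There is an absolute constant $C_0<\infty$ such that for every amenable transitive graph of superlinear growth, and all $q\ge2$, $\beta>0$ and $i\in\{0,1\}$,
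\[
\theta^i(\beta)=0\qquad\text{or}\qquad\theta^i(\beta)\ge1-\frac{C_0}{\beta D}.
\]
\end{theorem}

\section{Consequences and comments}

\begin{enumerate}[leftmargin=*,itemsep=0.8em,label=\arabic*.]

\item For integer $q$, the quantity $\theta^1$ is the spontaneous magnetization of the $q$-state Potts model. Theorem~\ref{thm:main} says that it jumps at $\beta_c$, where $q$ ordered Gibbs states coexist with a disordered one.

\item A standard conjecture \cite[Section 6.4]{Gri} is that the transition on $\mathbb Z^d$ is discontinuous for $q>Q(d)$, where $Q(2)=4$ and $Q(d)=2$ for $d\ge6$. The planar case was settled in \cite{DST,DGHMT}. In higher dimensions, the thresholds given by \cite{KS,LMMRS} tend to infinity with $d$. Biskup and Chayes \cite{BC} proved a jump for each fixed integer $q\ge3$ when $d$ is large enough in terms of $q$. Their proof uses reflection positivity, which fails for non-integer $q$ \cite{Bis}. To our knowledge it was open, even for integer $q$, whether a single threshold works in all dimensions. Theorem~\ref{thm:main} shows that one does.

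\item We do not obtain the conjectured value of $Q(d)$. Our proofs give $C_0=256000$ and $q_0=3e^{C_0}$, which we have not tried to optimize.

\item Theorem~\ref{thm:main} covers every Cayley graph of every amenable group that is not virtually cyclic. For $\mathbb Z^d$, it is uniform over all finite generating sets. (Suitably spread-out Potts interactions were treated for all $q\ge3$ in \cite{BCC,GM}.) Beyond lattices, the closest work we know is the Pirogov--Sinai theory of Cannon, Helmuth and Perkins \cite{CHP} for the hard-core model. It requires a basis of short cycles, and its constants depend on this basis and on the degree. We need no such basis. Our results therefore apply to the lamplighter group, whose minimal cutsets are not coarsely connected \cite{Tim}, and to groups of intermediate growth.

\item On a nonamenable transitive graph, Jonasson \cite{Jon} proved that $\phi^0\ne\phi^1$ for an interval of values of $\beta$, once $q$ is large enough in terms of the graph. Combined with Theorem~\ref{thm:main}, this gives phase coexistence at large $q$ on every transitive graph of superlinear growth.

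\item Easo, Severo and Tassion \cite{EST} bound the number of minimal cutsets of size $n$ in a uniformly transient graph by exhibiting a random process that outputs each of them with probability at least $c^n$. We use this principle in Proposition~\ref{prop:count}, with two changes. First, $\beta_c$ is of order $(\log q)/D$, so we can only afford an entropy of order $1/D$ per edge. We therefore output approximate cutsets, as is common in high dimensions \cite{Sap,GK}. Second, we use the uniform transience of an auxiliary network, so $G$ itself may be recurrent. For recent related work on Bernoulli percolation with edge weights, see \cite{HST}.

\item Several other ideas are borrowed. The growth estimate \eqref{eq:growth} is in the spirit of \cite{BFT}, and the averaging over geodesics in Lemma~\ref{lem:form} comes from \cite{CSC}. Lemma~\ref{lem:guess} is a form of the resistance bound on the number of mistakes in online graph labelling \cite{HP,HL}. The colouring in Section~\ref{sec:background} appears in \cite{BGJ}, and the random ordering in Lemma~\ref{lem:free} is Shapley's \cite{Sha}.

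\end{enumerate}

\section{Background and notation}\label{sec:background}

From now on, $G$ is amenable and has superlinear growth, and $q\ge2$. We set
\[
p:=1-e^{-\beta},\qquad v:=e^\beta-1,\qquad L:=1600/D .
\]

\subsection*{Sets and boundaries}
For a finite set $S\subset V$, let $E(S)$ be the set of edges with both endpoints in $S$, and let $\Eb(S):=E(S)\cup\partial S$. Note that $|\Eb(S)|=(D|S|+|\partial S|)/2$. Orient each edge arbitrarily, and for $e=(x,y)$ put $\nabla S(e):=\mathbf 1_S(x)-\mathbf 1_S(y)$. We measure how far $\partial S$ is from being part of the boundary of a set $A$ by
\[
w(S,A):=|\{e\in\partial S:\nabla S(e)\ne\nabla A(e)\}| .
\]

\subsection*{Random-cluster measures}
A configuration $\omega$ is a set of edges, called open. Let $k_S(\omega)$ be the number of clusters of $(V,\omega)$ that are contained in $S$, and define
\[
Z^0(S):=\sum_{\omega\subset E(S)}v^{|\omega|}q^{k_S(\omega)},\qquad
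Z^1(S):=\sum_{\omega\subset\Eb(S)}v^{|\omega|}q^{k_S(\omega)} .
\]
Normalizing the summands gives probability measures $\phi^0_S$ and $\phi^1_S$. We use the following standard facts; see \cite{Gri,HJL}.
\begin{itemize}[leftmargin=*]
\item Both measures are stochastically increasing in $\beta$. Each edge is closed with probability at least $e^{-\beta}$, conditionally on the others.
\item The measure $\phi^0_S$ is stochastically increasing in $S$. The probability $\phi^1_S(x\leftrightarrow V\setminus S)$ decreases to $\theta^1$ as $S\uparrow V$. In particular, $\theta^1$ is right-continuous in $\beta$.
\item The limits $\phi^i=\lim_{S\uparrow V}\phi^i_S$ are automorphism-invariant, tail-trivial and positively associated, and $\theta^0\le\theta^1$. By amenability, each has at most one infinite cluster almost surely \cite{BK,HJ}.
\end{itemize}
If $\Lambda\subset\Delta$ and the edges outside $\Eb(\Lambda)$ are fixed, then $k_\Delta-k_\Lambda$ varies by at most $|\partial\Lambda|$. Hence every function $g\ge0$ of the edges in $\Eb(\Lambda)$ satisfies
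\begin{equation}\label{eq:bc}
\phi^i[g]\le q^{|\partial\Lambda|}\,\phi^1_\Lambda[g].
\end{equation}

\subsection*{Colouring the clusters}
Sample $\omega$ from $\phi^0_S$ or $\phi^1_S$, and let $F=E(S)$ or $F=\Eb(S)$ accordingly. Colour each cluster contained in $S$ blue with probability $1-1/q$, independently, and colour everything else red. Let $A$ be the set of blue vertices. The pair $(\omega,A)$ has weight $v^{|\omega|}(q-1)^{k_A(\omega)}\mathbf 1_{\omega\cap\partial A=\emptyset}$. So, given $A$, the edges of $F\setminus\Eb(A)$ are open independently with probability $p$, and independently of the other edges. Summing over $\omega$, the weight of $A$ is
\[
W_F(A):=z(A)\,e^{\beta|F\setminus\Eb(A)|},\qquad\text{where}\quad
z(A):=\sum_{\omega\subset E(A)}v^{|\omega|}(q-1)^{k_A(\omega)} .
\]
In particular,
\begin{equation}\label{eq:colour}
Z^0(S)=\sum_{A\subset S}W_{E(S)}(A),\qquad
Z^1(S)=\sum_{A\subset S}W_{\Eb(S)}(A).
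\end{equation}

\section{A uniformly transient network with small cuts}

The aim of this section is a rule for guessing a set from partial information. We start by building the Dirichlet form of a long-range network on $V$. Its cuts are no larger than those of $G$, and its effective conductance to infinity is of order $D$.

\begin{lemma}\label{lem:form}
There is a quadratic form $\cE$ on finitely supported functions $g:V\to\mathbb R$ such that for every finite set $S$, every $g$ and every vertex $x$,
\[
\cE(\mathbf 1_S)\le|\partial S|\qquad\text{and}\qquad\cE(g)\ge\frac{D}{400}\,g(x)^2 .
\]
In particular, $|\partial S|\ge1/L$ for every finite non-empty set $S$.
\end{lemma}

\begin{proof}
By transitivity and compactness, $G$ contains a bi-infinite geodesic $(\gamma_j)_{j\in\mathbb Z}$. Let $r\ge1$. Since the growth is superlinear, some vertex $y$ is at distance exactly $2r+1$ from this geodesic, and we may assume that $d(y,\gamma_0)=2r+1$. The balls of radius $r$ around $y$, $\gamma_0$, $\gamma_{2r+1}$ and $\gamma_{-2r-1}$ are disjoint and lie in $B_{3r+1}(\gamma_0)$. Setting $r_0:=1$ and $r_{k+1}:=3r_k+1$, we get
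\begin{equation}\label{eq:growth}
|B_{r_k}|\ge4^kD\qquad\text{and}\qquad r_k+1\le2\cdot3^k .
\end{equation}
Let $\cE_0(g):=\sum_{\{x,y\}\in E}(g(x)-g(y))^2$, and for $k\ge1$ let
\[
\cE_k(g):=\frac{1}{2\cdot3^k|B_{r_k}|}\sum_{(x,y):\,d(x,y)\le r_k}(g(x)-g(y))^2 .
\]

We claim that $\cE_k(\mathbf 1_S)\le|\partial S|$. This is clear for $k=0$, so let $k\ge1$ and $r=r_k$. For each ordered pair at distance at most $r$, choose a geodesic between its points uniformly at random. The expected number $n$ of these geodesics that visit a given vertex is the same for all vertices. For every finite $\Lambda$,
\[
n|\Lambda|\le(r+1)\,|B_r|\,|\{x:d(x,\Lambda)\le r\}|,
\]
so a F{\o}lner sequence gives $n\le(r+1)|B_r|$. If exactly one point of a pair lies in $S$, then its geodesic visits the inner endpoint of an edge of $\partial S$. There are thus at most $n|\partial S|$ such pairs, which proves the claim.

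Next, fix $x$. Let $Y_0=x$ and, given $Y_k$, let $Y_{k+1}$ be uniform in $B_{r_k}(Y_k)$. For $k\ge1$, the atoms of the law of $Y_k$ have mass at most $4^{1-k}/D$ by \eqref{eq:growth}. Therefore, for all $k\ge0$,
\[
\EE\big[(g(Y_{k+1})-g(Y_k))^2\big]\le\frac{\alpha_k^2}{D}\,\cE_k(g),
\]
where $\alpha_0:=1$ and $\alpha_k:=\sqrt{8(3/4)^k}$ for $k\ge1$. The sum $\alpha:=\sum_k\alpha_k$ is less than $20$. Define $\cE:=\alpha^{-1}\sum_k\alpha_k\cE_k$, so that $\cE(\mathbf 1_S)\le|\partial S|$. Since $\EE g(Y_k)\to0$, telescoping and Cauchy--Schwarz give
\[
g(x)^2\le\frac1D\Big(\sum_k\alpha_k\sqrt{\cE_k(g)}\Big)^2\le\frac{\alpha^2}{D}\,\cE(g).\qedhere
\]
\end{proof}

Fix a finite set $\Lambda$. Given $Y\subset X\subset\Lambda$, let $h$ be the unique minimizer of $\cE$ among the functions that equal $\mathbf 1_Y$ on $X$ and vanish outside $\Lambda$. Define the \emph{guess}
\[
\mathsf S(X,Y):=\{h>1/2\}.
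\]
It is a subset of $\Lambda$ whose intersection with $X$ is $Y$. A guess that has been corrected many times has a large boundary.

\begin{lemma}\label{lem:guess}
Let $A\subset\Lambda$ and $X_0\subset\dots\subset X_t\subset\Lambda$, and put $S_j:=\mathsf S(X_j,A\cap X_j)$. If $X_j$ meets $S_{j-1}\triangle A$ for every $1\le j\le t$, then $t\le L|\partial S_t|$.
\end{lemma}

\begin{proof}
Let $h_j$ be the minimizer that defines $S_j$. The function $h_j-h_{j-1}$ vanishes on $X_{j-1}$ and outside $\Lambda$, so it is $\cE$-orthogonal to $h_{j-1}$. Its absolute value is at least $1/2$ at any vertex of $X_j\cap(S_{j-1}\triangle A)$. By Lemma~\ref{lem:form},
\[
\cE(h_j)=\cE(h_{j-1})+\cE(h_j-h_{j-1})\ge\cE(h_{j-1})+1/L .
\]
Since $\mathbf 1_{S_t}$ satisfies the constraints that define $h_t$, we obtain $t/L\le\cE(h_t)\le\cE(\mathbf 1_{S_t})\le|\partial S_t|$.
\end{proof}

\section{Approximate cutsets via a randomized algorithm}

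We now prove our counting estimate. Given a set $A$, we construct a random set $\bS$ whose boundary roughly follows part of $\partial A$. We then compare its law with the output of an algorithm that knows nothing about $A$.

\begin{proposition}\label{prop:count}
Let $X\subset\Lambda$ be finite sets and let $\beta\ge160L$. There is a probability measure $Q$ on the subsets of $\Lambda$ with the following property. For every $A\subset\Lambda$, one can couple Bernoulli percolation $\xi\subset\Eb(\Lambda)$ of parameter $p$ with a random set $\bS\subset\Lambda$ so that
\begin{align}
&\bS\cap X=A\cap X,\tag{P1}\label{P1}\\
&\xi\cap\partial\bS\subset\partial A,\tag{P2}\label{P2}\\
&\mathbb P(\bS=S)\le2^{|X|}\,Q(S)\exp\Big(\frac{3\beta}{32}|\partial S|-\frac\beta2w(S,A)\Big)\quad\text{for all }S\subset\Lambda.\tag{P3}\label{P3}
\end{align}
\end{proposition}

\begin{proof}
Order the edges of $\Eb(\Lambda)$. Give each edge an infinite stack of independent coins, each showing heads with probability $p$. Let $\xi$ be the set of edges whose first coin is heads.

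The algorithm maintains a set of vertices labelled $0$ or $1$, the guess $S$ computed from these labels, and a record $\rho:\Eb(\Lambda)\to\{-1,0,1\}$. Initially $X$ is labelled by $\mathbf 1_A$ and $\rho\equiv0$. As long as $\rho\ne\nabla S$, we \emph{inspect} the first edge $e$ at which they differ, as follows.
\begin{itemize}[leftmargin=*]
\item Set $\rho(e):=\nabla S(e)$ and take the next coin from the stack of $e$.
\item Call the inspection \emph{faulty} if $\nabla S(e)\ne\nabla A(e)$. Call it a \emph{hit} if it is faulty and the coin is heads.
\item After a hit, label the endpoints of $e$ that lie in $\Lambda$ by $\mathbf 1_A$, and recompute $S$.
\end{itemize}
The guess changes only when a new vertex is labelled, so the algorithm stops. Let $\bS$ be the final guess. Let $N$, $M$ and $H$ be the numbers of inspections, faulty inspections and hits.

Guesses respect labels, which gives \eqref{P1}. For the same reason, after a hit at $e$ we have $\nabla S(e)=\nabla A(e)$ at all later times. Every edge $e\in\partial\bS$ is inspected, and the first inspection of any edge records a non-zero value. If such an edge belonged to $\xi\setminus\partial A$, its first inspection would be a hit, forcing $\nabla\bS(e)=0$. This proves \eqref{P2}.

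For \eqref{P3}, we use three deterministic bounds:
\begin{equation}\label{eq:three}
H\le L|\partial\bS|,\qquad w(\bS,A)\le M-H,\qquad N\le2M+|\partial\bS| .
\end{equation}
The first is Lemma~\ref{lem:guess}, because each hit labels a vertex of $S\triangle A$. The second holds because the last inspection of an edge counted by $w(\bS,A)$ is faulty and is not a hit. For the third, note that two successive inspections of an edge $e$ record different values, so at least one of them is faulty. With the obvious notation, $N_e\le2M_e+1$. Equality forces the first and last inspections of $e$ to be non-faulty. In that case the final record equals the first one, which is non-zero, so $e\in\partial\bS$. Summing over $e$ gives the bound.

The \emph{transcript} $\tau$ of a run lists the initial labels, which inspections were hits, and the new labels assigned at each hit. It determines the successive guesses and inspected edges. Any transcript that can occur has probability
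\[
\mathbb P(\tau)=p^He^{-\beta(M-H)} .
\]
Now run the algorithm blindly: declare each inspection to be a hit with probability $p/32$, and choose every label, including the initial ones, by a fair coin. Let $Q$ denote the law of the resulting transcript, and also that of its final guess. It does not depend on $A$. Each hit assigns at most two new labels, and $1-p/32\ge e^{-p/16}$, so the transcript above satisfies
\[
Q(\tau)\ge2^{-|X|}(p/128)^He^{-pN/16}.
\]
By \eqref{eq:three} and $p\le\min(\beta,1)$,
\[
\frac{pN}{16}\le\frac\beta8(M-H)+\frac H8+\frac\beta{16}|\partial\bS| .
\]
Using $\log128+1/8<5$, then \eqref{eq:three} and $5L\le\beta/32$, we find that
\[
\frac{\mathbb P(\tau)}{Q(\tau)}
\le2^{|X|}e^{5H+\frac\beta{16}|\partial\bS|-\frac\beta2(M-H)}
\le2^{|X|}e^{\frac{3\beta}{32}|\partial\bS|-\frac\beta2w(\bS,A)} .
\]
Summing over the transcripts with final guess $S$ gives \eqref{P3}.
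\end{proof}

\section{The cost of a cutset via monotonicity}

No symmetry exchanges the ordered and disordered phases, so a Peierls estimate must cancel volume terms by other means. The next lemma does this for sets of any shape and at every temperature.

\begin{lemma}\label{lem:free}
There is a number $f=f(G,\beta,q)$ such that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $Z^0(S)\le e^{f|S|}$ and $Z^1(S)\le e^{f|S|+\beta|\partial S|/2}$ for every finite $S$;
\item $Z^1(\Lambda)=e^{f|\Lambda|+o(|\Lambda|)}$ along every F{\o}lner sequence;
\item $\limsup_{\Delta\uparrow V}Z^0(\Delta\setminus S)/Z^0(\Delta)\le e^{-f|S|}$ for every finite $S$.
\end{enumerate}
Moreover, $\theta^1(\beta)\le e^{\beta D/2}/q$.
\end{lemma}

\begin{proof}
Let $\Psi^0(S):=\log Z^0(S)$ and $\Psi^1(S):=\log Z^1(S)-\beta|\partial S|/2$. Both vanish on the empty set. For $x\notin S$, write $S'=S\cup\{x\}$ and $\delta^i_x(S):=\Psi^i(S')-\Psi^i(S)$. We have
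\begin{align*}
\delta^0_x(S)&=\log q-\log\phi^0_{S'}(x\text{ is isolated}),\\
\delta^1_x(S)&=\frac{\beta D}2-\log\Big(\frac1q+\Big(1-\frac1q\Big)\phi^1_{S'}(x\leftrightarrow V\setminus S')\Big).
\end{align*}
The first identity is immediate. In the second, the argument of the logarithm is the probability that $x$ is red in the colouring of $\phi^1_{S'}$. By \eqref{eq:colour}, this probability also equals $e^{\beta(|\Eb(S')|-|\Eb(S)|)}Z^1(S)/Z^1(S')$, and the formula for $|\Eb(\cdot)|$ gives the identity. By the facts in Section~\ref{sec:background}, both increments are bounded and non-decreasing in $S$.

Let $(U_y)_{y\in V}$ be independent uniform variables on $[0,1]$, and set
\[
a^i(x,S):=\EE\,\delta^i_x(\{y\in S:U_y<U_x\}).
\]
Adding the vertices of $S$ in increasing order of $U$ shows that $\Psi^i(S)=\sum_{x\in S}a^i(x,S)$. As $S\uparrow V$, the quantity $a^i(x,S)$ increases to a limit $f^i$, which does not depend on $x$ by transitivity. Thus $\Psi^i(S)\le f^i|S|$.

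Along a F{\o}lner sequence, for each fixed $r$, all but $o(|\Lambda|)$ vertices $x\in\Lambda$ satisfy $B_r(x)\subset\Lambda$. Hence $\Psi^i(\Lambda)/|\Lambda|\to f^i$. Also,
\[
Z^0(\Lambda)/Z^1(\Lambda)=\phi^1_\Lambda(\partial\Lambda\text{ is closed})\in[e^{-\beta|\partial\Lambda|},1],
\]
so $f^0=f^1=:f$. This proves (i) and (ii). For (iii), monotonicity gives
\[
\Psi^0(\Delta)-\Psi^0(\Delta\setminus S)\ge\sum_{x\in S}a^0(x,\Delta)\longrightarrow f|S| .
\]
Finally, $\delta^0_x\ge\log q$ and $\delta^1_x\le\beta D/2-\log\theta^1$, so $\log q\le f\le\beta D/2-\log\theta^1$.
\end{proof}

The second lemma splits the model along a cut that is mostly blue on one side and red on the other.

\begin{lemma}\label{lem:cut}
Let $S$ and $T$ be disjoint finite sets joined by $m$ edges, and let $F=E(S)\cup\Eb(T)$. For $A\subset S\cup T$, let $u(A)$ be the number of these $m$ edges that do not join $S\cap A$ to $T\setminus A$. Then
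\[
\sum_{A\subset S\cup T}W_F(A)\,e^{-2\beta u(A)}\le e^{-\beta m}Z^0(S)Z^1(T).
\]
\end{lemma}

\begin{proof}
Among the $m$ edges, let $j_1$ have both endpoints in $A$, let $j_2$ have no endpoint in $A$, and let $j_3$ have an endpoint in $T\setminus A$. Closing edges cannot reduce the number of clusters, and $q-1\ge1$, so $z(A)\le e^{\beta j_1}z(A\cap S)z(A\cap T)$. Comparing the remaining factors edge by edge,
\[
W_F(A)\le e^{\beta(j_1+j_2-j_3)}\,W_{E(S)}(A\cap S)\,W_{\Eb(T)}(A\cap T).
\]
We have $j_1+j_2\le u(A)$ and $j_3\ge m-u(A)$. Now sum over $A$ and use \eqref{eq:colour}.
\end{proof}

\section{Proof of Theorem~\ref{thm:gap}}

Take $C_0:=160LD=256000$. Fix $i$ with $\theta:=\theta^i(\beta)>0$. We may assume that $\beta\ge160L$, since the claim is trivial otherwise. We will separate a sparse set of blue vertices from the infinite cluster, and estimate the size of the separating cutset from above and below.

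Say that $x$ is \emph{$r$-tied} to a set $K$ if every $U\subset B_r(x)\setminus K$ containing $x$ is joined to $B_r(x)\setminus U$ by at least $1/L$ edges. This property is increasing in $r$ and in $K$. Let $K_\infty$ be the set of vertices in infinite clusters. We claim that, $\phi^i$-almost surely, $o$ is $r$-tied to $K_\infty$ for some $r$.

If there is no such $r$, compactness gives a set $U\ni o$ that avoids $K_\infty$ and has $|\partial U|<1/L$. By Lemma~\ref{lem:form}, $U$ is infinite. There are only countably many infinite sets with finite boundary, and each contains arbitrarily large balls. By invariance and tail-triviality, the probability that a ball avoids $K_\infty$ tends to $0$ with its radius tending to infinity, uniformly in its centre. So almost surely all of these sets meet $K_\infty$, which proves the claim.

Let $\cC$ be the cluster of $o$. Given $\varepsilon>0$, we can now fix $r$ such that
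\begin{equation}\label{eq:tied}
\phi^i\big(\cC\subset B_r(o)\text{ and $o$ is $r$-tied to }K_\infty\big)\ge1-\theta-\varepsilon .
\end{equation}
Let $\Lambda$ run through a F{\o}lner sequence. Choose a maximal set $X$ such that the balls $B_r(x)$, $x\in X$, are disjoint and contained in $\Lambda$. Then
\begin{equation}\label{eq:X}
|X|\ge(1-o(1))\,|\Lambda|/|B_{2r}| .
\end{equation}

Sample the blue set $A$ of $\phi^1_\Lambda$ and then, given $A$, the pair $(\xi,\bS)$ from Proposition~\ref{prop:count}. Let $\omega$ agree with $\xi$ on $\Eb(\Lambda)\setminus\Eb(A)$, and sample its other edges independently of $(\xi,\bS)$ from their conditional law given $A$. Then $(\omega,A)$ is a coloured sample of $\phi^1_\Lambda$.

\subsection*{Upper bound}
Fix $S\subset\Lambda$ and apply Lemma~\ref{lem:cut} with $T=\Lambda\setminus S$. Here $\Eb(\Lambda)\setminus F\subset\partial\Lambda$ and $u(A)\le w(S,A)$, and both $|\partial S|$ and $|\partial T|$ are at most $m+|\partial\Lambda|$. By Lemma~\ref{lem:free}(i),
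\[
Z^1(\Lambda)\,\EE\,e^{-2\beta w(S,A)}
\le e^{\beta|\partial\Lambda|-\beta m}Z^0(S)Z^1(T)
\le e^{f|\Lambda|+2\beta|\partial\Lambda|-\beta|\partial S|/2}.
\]
Lemma~\ref{lem:free}(ii) and Jensen's inequality then give $\EE\,e^{-\beta w(S,A)/2}\le e^{o(|\Lambda|)-\beta|\partial S|/8}$, uniformly in $S$. We average \eqref{P3} over $A$ and use $\sum_SQ(S)=1$ to obtain
\begin{equation}\label{eq:upper}
\EE\,e^{\beta|\partial\bS|/32}\le2^{|X|}e^{o(|\Lambda|)} .
\end{equation}

\subsection*{Lower bound}
Let $K$ be the set of vertices connected to $V\setminus\Lambda$ in $\omega$. Let $Y$ be the number of vertices of $X\setminus K$ that are $r$-tied to $K$. Both depend only on the edges in $\Eb(\Lambda)$.

The vertices of $K$ are red, so the open edges between them lie in $\xi\setminus\partial A$. By \eqref{P2}, none of these edges is in $\partial\bS$. As $\bS\subset\Lambda$, it follows that $\bS\cap K=\emptyset$.

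If a vertex $x$ counted by $Y$ is blue, then $x\in\bS$ by \eqref{P1}, and so at least $1/L$ edges of $\partial\bS$ lie inside $B_r(x)$. These balls are disjoint, and given $\omega$, each such $x$ is blue with probability at least $1/2$. Hence $\EE[\,|\partial\bS|\mid\omega]\ge Y/(2L)$. By Jensen's inequality and \eqref{eq:bc},
\begin{equation}\label{eq:lower}
\EE\,e^{\beta|\partial\bS|/32}
\ge\phi^1_\Lambda\big[e^{\beta Y/(64L)}\big]
\ge q^{-|\partial\Lambda|}\exp\Big(\frac{\beta\,\phi^i[Y]}{64L}\Big).
\end{equation}

Under $\phi^i$ we have $K\supset K_\infty$, so \eqref{eq:tied} gives $\phi^i[Y]\ge(1-\theta-\varepsilon)|X|$. Take logarithms in \eqref{eq:upper} and \eqref{eq:lower}, divide by $|X|$, and pass to the limit using \eqref{eq:X}. This yields
\[
\frac{\beta}{64L}(1-\theta-\varepsilon)\le\log2 .
\]
Since $\varepsilon$ was arbitrary, $1-\theta\le64L/\beta\le C_0/(\beta D)$. \qed

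\section{Proof of Theorem~\ref{thm:main}}

Let $q\ge q_0:=3e^{C_0}$, and set
\[
\beta_0:=\frac{2C_0}{D}=320L,\qquad\beta_1:=\frac2D\log\frac q2>\beta_0 .
\]
By Theorem~\ref{thm:gap},
\begin{equation}\label{eq:dichotomy}
\theta^i(\beta)\in\{0\}\cup[\tfrac12,1]\qquad\text{for all }\beta\ge\beta_0\text{ and }i\in\{0,1\}.
\end{equation}

\subsection*{The wired measure}
For $\beta_0\le\beta<\beta_1$, Lemma~\ref{lem:free} gives $\theta^1(\beta)<1/2$, and hence $\theta^1(\beta)=0$. So $\beta_c\ge\beta_1>\beta_0$. By \eqref{eq:dichotomy}, $\theta^1(\beta)\ge1/2$ for every $\beta>\beta_c$. Right-continuity gives $\theta^1(\beta_c)\ge1/2$.

\subsection*{The free measure}
By \eqref{eq:dichotomy}, it is enough to show that $\theta^0(\beta_c)<1/2$. Fix $k\ge1$. We first find a set $X\ni o$ of $k$ vertices such that
\begin{equation}\label{eq:spread}
|\partial S|\ge k/L\qquad\text{for every finite }S\supset X .
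\end{equation}
Bernoulli percolation on $G$ has $p_c<1$. So by \cite[Theorem 1]{EST}, only finitely many minimal cutsets of size at most $k/L$ separate $o$ from infinity. Consequently, finite connected sets with at most $k/L$ boundary edges have bounded diameter. Choose the points of $X$ farther apart than this bound. If a component of $S$ contains two of them, then \eqref{eq:spread} holds. Otherwise $S$ has at least $k$ components, and \eqref{eq:spread} follows from Lemma~\ref{lem:form}.

Let $\beta_0\le\beta<\beta_c$, and let $\cC$ be the cluster of $o$. Fix a finite set $\Lambda\supset X$ and a subset $S\subset\Lambda$. Take a finite $\Delta$ with $\Eb(\Lambda)\subset E(\Delta)$, and let $A$ be the blue set of $\phi^0_\Delta$. Lemma~\ref{lem:cut}, applied to the pair $(\Delta\setminus S,S)$, gives
\[
\EE\,e^{-2\beta u(A)}\le e^{-\beta|\partial S|}Z^1(S)\,\frac{Z^0(\Delta\setminus S)}{Z^0(\Delta)} .
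\]
Here $u(A)$ counts the edges of $\partial S$ that fail to be red inside and blue outside. Given $\omega$, the cluster $\cC$ is red with probability $1/q$. Conditionally on this too, the mean of $u(A)$ is at most $w(S,\cC)+|\partial S|/q$. By Jensen's inequality,
\[
\EE\,e^{-2\beta u(A)}\ge\frac1q\,e^{-2\beta|\partial S|/q}\,\phi^0_\Delta\big[e^{-2\beta w(S,\cC)}\big].
\]
Restrict to the local event $\{\cC\subset\Lambda\}$ and let $\Delta\uparrow V$. Parts (i) and (iii) of Lemma~\ref{lem:free} give
\[
\phi^0\big[e^{-2\beta w(S,\cC)}\mathbf 1_{\cC\subset\Lambda}\big]
\le q\,e^{-(\frac12-\frac2q)\beta|\partial S|}.
\]
As $q\ge32$, another application of Jensen's inequality yields
\begin{equation}\label{eq:freepeierls}
\phi^0\big[e^{-\beta w(S,\cC)/2}\mathbf 1_{\cC\subset\Lambda}\big]\le q\,e^{-7\beta|\partial S|/64}.
\end{equation}

Now use Proposition~\ref{prop:count} with $\cC$ in the role of $A$. Whenever $X\subset\cC\subset\Lambda$, properties \eqref{P1} and \eqref{P3} imply that
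\[
1\le2^k\sum_{X\subset S\subset\Lambda}Q(S)\,e^{\frac{3\beta}{32}|\partial S|-\frac\beta2w(S,\cC)} .
\]
Taking expectations and using \eqref{eq:freepeierls}, \eqref{eq:spread} and $\beta\ge320L$, we get
\[
\phi^0(X\subset\cC\subset\Lambda)
\le q\,2^k\sum_{X\subset S\subset\Lambda}Q(S)\,e^{-\beta|\partial S|/64}
\le q\,(2e^{-5})^k .
\]
Since $\beta<\beta_c$, the cluster $\cC$ is almost surely finite, so letting $\Lambda\uparrow V$ gives $\phi^0(X\subset\cC)\le q(2e^{-5})^k$.

By monotonicity, the same bound holds for every finite-volume measure $\phi^0_\Delta$. These measures are continuous in $\beta$, so the bound holds for them at $\beta_c$ as well. The event $\{X\subset\cC\}$ is an increasing union of local events, so the bound passes to $\phi^0$ at $\beta_c$. Positive association and uniqueness of the infinite cluster now give
\[
\theta^0(\beta_c)^k\le q\,(2e^{-5})^k .
\]
Letting $k\to\infty$, we conclude that $\theta^0(\beta_c)\le2e^{-5}<1/2$. \qed

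\end{document}
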